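\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcounter{pt}[section]
\newcommand{\point}{\medskip\noindent\refstepcounter{pt}{\bf\thept\ -\ }}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Analysis of the Bose--Hubbard model at all couplings]{Analysis of the Bose--Hubbard model at all couplings: Uniqueness, Continuity and Condensate Fraction}
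\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bose--Hubbard model has long been expected to have no coexisting phases, apart from the choice of the phase of the condensate. We prove this in the following form, in every dimension, at every temperature including zero, and for all values of the hopping, the repulsion and the chemical potential. The Gibbs states have a thermodynamic limit, and this limit is unchanged by vanishing perturbations of the coefficients, however inhomogeneous. It follows that there is no first order transition, no crystal and no supersolid. We also show that the condensate density obtained by differentiating the pressure equals the off-diagonal long-range order of the limit state, and that it tends to zero at the edges of every Mott plateau. The proof resembles the way Carlen, Jauslin and Lieb compare two solutions of Lieb's simple equation: the difference is transported by a positive kernel that depends only on the sum.
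\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Bose--Hubbard Hamiltonian
\begin{equation}\label{BH}
H=-t\sum_{|x-y|=1}a_x^*a_y+\frac U2\sum_x n_x(n_x-1)-\mu\sum_x n_x
\end{equation}
on $\Z^d$, $d\ge1$. Here $a_x$ are bosonic annihilation operators, $n_x=a_x^*a_x$, the first sum is over ordered pairs, $t>0$, $U>0$ and $\mu\in\R$. We consider grand canonical Gibbs states at inverse temperature $\beta\in(0,\infty]$. The value $\beta=\infty$ stands for the ground state, defined as the limit $\beta\to\infty$ in finite volume.

The accepted phase diagram of this model is that of Fisher, Weichman, Grinstein and Fisher \cite{FWGF89}. It consists of Mott insulators, a superfluid and a normal fluid, separated by continuous transitions. In this picture gauge symmetry is the only symmetry that breaks, and distinct phases never coexist. The problem addressed here is to prove the absence of coexistence without any small parameter. It includes the existence of the thermodynamic limit of the correlation functions.

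Rigorous results on \eqref{BH} mostly concern special regimes. These include small hopping, where the Mott phase has been constructed \cite{FFU06}, large coordination number \cite{FPP26}, and low density \cite{MNW26}. Condensation is known for hard-core bosons at half filling \cite{KLS88}, and has recently been proved for the dilute hard-sphere gas in the continuum \cite{OAI26}. Such results do not say how many phases there are. For the Ising model that question was answered at all temperatures by Bodineau \cite{Bo06} and Raoufi \cite{Ra20}. For the classical plane rotator it was answered in \cite{MMP78} wherever the pressure is differentiable in the temperature. These proofs use correlation inequalities. Quantum versions of the inequalities exist for hard-core bosons at half filling \cite{BLU16}, but we know of none for \eqref{BH}. Lee--Yang methods \cite{SF71,RT26} control quantum spin systems in a symmetry breaking field, with bounds that degenerate as the field is removed.

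Our argument has a parallel in the work of Carlen, Jauslin and Lieb \cite{CJL21} on the simple equation of \cite{Li63}, an effective equation obtained by treating the positive ground state of a Bose gas as a probability measure. To show that the solution $u$ depends regularly on its parameters, they subtract two solutions and use
\[
\tilde u*\tilde u-u*u=(\tilde u+u)*(\tilde u-u).
\]
The difference then solves a linear equation whose operator depends on the two solutions only through their sum, and whose inverse is the Green function of a Markov process. Positivity of this Green function replaces perturbation theory. They compute the condensate fraction in the same way, by adding a small multiple of the projection on the condensate to the Hamiltonian and differentiating.

We compare two states of the many-body system. If $n$ and $n'$ are the occupation numbers of a site in two independent copies, then
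\begin{equation}\label{key}
\binom n2+\binom{n'}2=\binom{n+n'}2-nn'.
\end{equation}
The first term on the right depends only on the sum. The second has the right sign to generate a positive expansion. As a result, the difference of the two copies is transported along random lines whose weights depend only on the sum. Two different phases could differ only through infinite lines, and we show that infinite lines carry no difference.

\subsection{Main results}

Let $\Lambda_m\subset\Z^d$ be cubes whose sides tend to infinity, and let
\begin{equation}\label{Hm}
H_m=-\sum_{x,y\in\Lambda_m}t^m_{xy}a_x^*a_y+\frac{U_m}2\sum_{x\in\Lambda_m}n_x(n_x-1)-\sum_{x\in\Lambda_m}\mu^m_xn_x,
\end{equation}
with $t^m_{xy}=t^m_{yx}\ge0$, $t^m_{xx}=0$ and $U_m>0$. Put
\[
\delta^m_x:=|U_m-U|+|\mu^m_x-\mu|+\sum_{y\in\Lambda_m}\big|t^m_{xy}-t\one_{|x-y|=1}\big|.
\]
We call the sequence \emph{admissible} if
\[
\sup_{m,x}\delta^m_x<\infty\qquad\text{and}\qquad\frac1{|\Lambda_m|}\sum_x\delta^m_x\to0 .
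\]
Its Gibbs states at inverse temperature $\beta$ are denoted by $\langle\cdot\rangle_m$. Free and periodic boundary conditions are admissible. So is the addition of any bounded potential multiplied by a constant that tends to zero, however slowly.

A \emph{local observable} is a bounded operator, or a polynomial in the $a_x,a_x^*$, acting on finitely many sites. We write $O_x$ for the translate of $O$ by $x$.

\begin{theorem}[Uniqueness]\label{theo:unique}
For all $t,U>0$, $\mu\in\R$ and $\beta\in(0,\infty]$ there is a translation invariant state $\omega$ such that, for every admissible sequence and every local observable $O$,
\begin{equation}\label{unique}
\lim_{m\to\infty}\frac1{|\Lambda_m|}\sum_x\big|\langle O_x\rangle_m-\omega(O)\big|=0 .
\end{equation}
The sum is over those $x$ for which $O_x$ acts inside $\Lambda_m$.
\end{theorem}

Note that the absolute value is inside the sum. No infinitesimal potential or modulation of the hopping, periodic or not, can produce a density wave or a bond order. In this sense the model has no crystalline or supersolid phase.

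Let $H_L$ be the Hamiltonian \eqref{BH} on the torus of side $L$, and let $p_L:=(\beta L^d)^{-1}\log\Tr e^{-\beta H_L}$. For $\beta=\infty$ this is minus the ground state energy per site. The limit $p:=\lim p_L$ is the pressure.

\begin{theorem}[Continuity]\label{theo:cont}
For every local observable $O$, the expectation $\omega(O)$ is continuous in $(t,U,\mu,\beta)$ for $\beta<\infty$, and in $(t,U,\mu)$ for $\beta=\infty$. The pressure is continuously differentiable in the same variables.
\end{theorem}

The next theorem concerns the condensate. Let $B_R:=[-R,R]^d\cap\Z^d$. The off-diagonal long-range order of $\omega$ is
\begin{equation}\label{rho0}
\rho_0:=\lim_{R\to\infty}\frac1{|B_R|^2}\sum_{x,y\in B_R}\omega(a_x^*a_y).
\end{equation}
By Bochner's theorem the limit exists and is the mass of the momentum distribution at the origin. Moreover, the same average over any finite set is at least $\rho_0$. Following \cite{CJL21}, we let $\langle\cdot\rangle_{\epsilon,L}$ be the Gibbs state of
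\[
H_L-\epsilon N_0,\qquad N_0:=L^{-d}\sum_{x,y}a_x^*a_y .
\]
We also let $\langle\cdot\rangle^h_L$ be the Gibbs state of $H_L-h\sum_x(a_x+a_x^*)$. Bogoliubov's order parameter is $m_*:=\lim_{h\downarrow0}\limsup_L\langle a_x\rangle^h_L$.

\begin{theorem}[Condensate fraction]\label{theo:cond}
For all values of the parameters,
\begin{equation}\label{FH}
\lim_{\epsilon\downarrow0}\liminf_{L\to\infty}\frac{\langle N_0\rangle_{\epsilon,L}}{L^d}=\lim_{\epsilon\downarrow0}\limsup_{L\to\infty}\frac{\langle N_0\rangle_{\epsilon,L}}{L^d}=\rho_0,
\end{equation}
and $m_*^2\le\rho_0$.
\end{theorem}

It is known in great generality that condensation implies the breaking of gauge symmetry \cite{KT93,LSY05}. As explained in \cite{LSY05}, general arguments do not give the converse. Theorem~\ref{theo:cond} gives a converse for \eqref{BH}: if the symmetry is broken, then the gauge invariant state $\omega$ has long-range order.

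\begin{theorem}[Mott transition]\label{theo:mott}
Let $\beta=\infty$ and fix $t,U$. Suppose that the density is constant for $\mu\in(\mu_-,\mu_+)$, where $\mu_-<\mu_+$ are finite. Then $\rho_0=0$ on the closed interval $[\mu_-,\mu_+]$, and $\rho_0$ is continuous in $(t,U,\mu)$ at each point of this interval. In particular $\rho_0\to0$ as $\mu\downarrow\mu_+$ or $\mu\uparrow\mu_-$.
\end{theorem}

\begin{remark}
We do not prove that $\rho_0>0$ anywhere, and Theorem~\ref{theo:mott} does not cover the tips of the Mott lobes. The order $\rho_0$ is measured after the thermodynamic limit, and we do not show that it equals $\lim_L L^{-d}\langle N_0\rangle_{0,L}$. Theorem~\ref{theo:unique} concerns limits of admissible sequences, not arbitrary KMS states.
\end{remark}

\subsection{Tools for the proofs: two copies and their lines}

By rescaling $(t,U,\mu)$ we may assume that $\beta=2$ or $\beta=\infty$. The following bounds, proved in Section~\ref{sec:bounds}, are used throughout.

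\begin{lemma}\label{lem:bounds}
Consider Hamiltonians of the form \eqref{Hm} in which $U_m$, $1/U_m$, $|\mu^m_x|$ and $\sum_yt^m_{xy}$ are at most $C_0$, and let $\beta\ge2$. The following hold with constants that depend only on $C_0$ and $k$.
\begin{enumerate}
\item[(a)] $\langle n_x^k\rangle\le C_k$ for all $x$ and $k$.
\item[(b)] For $0\le s\le\beta$ and $Z:=\Tr e^{-\beta H}$,
\[
Z^{-1}\big|\Tr(e^{-(\beta-s)H}Ae^{-sH}B)\big|\le\tfrac12\langle A^*A+AA^*+B^*B+BB^*\rangle .
\]
This also holds for the sum of two such Hamiltonians on the tensor product.
\item[(c)] For two such Hamiltonians on the same set,
\[
\beta^{-1}|\log Z-\log Z'|\le C\sum_x\Big(|U-U'|+|\mu_x-\mu'_x|+\sum_y|t_{xy}-t'_{xy}|\Big).
\]
\end{enumerate}
\end{lemma}

Fix two admissible sequences $H_m$ and $H'_m$ on the same cubes. We work at an inverse temperature $\beta_m$. It equals $2$ if $\beta=2$. If $\beta=\infty$, it is any sequence of even integers tending to infinity. Accordingly we put $\T:=\R/2\Z$ or $\T:=\R$.

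\begin{definition}
A \emph{diagram} on $\Lambda_m\times[0,\beta_m]$ consists of $M\ge0$ particles and a permutation $\pi$ of them. Particle $i$ has a position $x_i(s)\in\Lambda_m$ and a color $c_i(s)\in\{0,1\}$, with $(x_i,c_i)(\beta_m)=(x_{\pi(i)},c_{\pi(i)})(0)$. These are constant except at finitely many \emph{events}, which are of three kinds.
\begin{itemize}
\item At a \emph{jump}, one particle changes its position.
\item At a \emph{cross}, two particles on the same site exchange their colors, which may be equal.
\item At a \emph{bar}, two particles on the same site have opposite colors just before, and opposite colors just after.
\end{itemize}
\end{definition}

Denote the coefficients of $H_m$ and $H'_m$ by the superscripts $(0)$ and $(1)$. With respect to Lebesgue measure on the times of the events, a diagram has the weight
\begin{equation}\label{weight}
\frac1{M!}\Big(\frac U2\Big)^{\#\mathrm{bars}}\prod_{\mathrm{jumps}}t^{(c)}_{xy}\ e^{-\int W ds},\qquad
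W:=-\sum_i\mu^{(c_i)}_{x_i}+\sum_{i<j}\one_{x_i=x_j}(1+U_{ij}).
\end{equation}
Here $c$ is the color of the particle that jumps. We set $U_{ij}:=U^{(c)}$ if $c_i=c_j=c$, and $U_{ij}:=U$ if $c_i\ne c_j$. Let $\PP_m$ be the normalized measure.

To see what $\PP_m$ represents, let $\mathsf T_{ij}$ exchange the colors of $i$ and $j$, and let $\mathsf B_{ij}:=\one_{c_i\ne c_j}(1+\mathsf T_{ij})$. Then \eqref{weight} is the Dyson expansion of the trace of $e^{-\beta_m\HH}$ over symmetric functions, where
\[
\HH:=-\sum_i(\text{hopping of }i)+W-\sum_{i<j}\one_{x_i=x_j}\Big(\mathsf T_{ij}+\frac U2\mathsf B_{ij}\Big).
\]
On symmetric functions $\one_{x_i=x_j}\mathsf T_{ij}=\one_{x_i=x_j}$. The crosses therefore cancel the $1$ in $W$, and the bars cancel the interaction between different colors, as in \eqref{key}. So $\HH$ acts as $H_m\otimes1+1\otimes H'_m$. Consequently the occupation numbers $\mathbf n$ and $\mathbf n'$ of the two colors are the independent Feynman--Kac processes of $H_m$ and $H'_m$. Up to relabeling, $\PP_m$ is invariant under rotations of the time circle.

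Now cut the worldlines at the crosses and bars, and reconnect them as follows. At a cross, join the lower end of each particle to the upper end of the other. At a bar, join the two lower ends, and join the two upper ends. The resulting curves are the \emph{lines}. We orient color $0$ upward in time and color $1$ downward, which orients each line consistently. To \emph{reverse} a line, or an arc of a line, is to change all the colors on it. If both colors have the same coefficients and $U_m=U$, reversing a line does not change the weight.

We measure length along a line by its \emph{duration}, the total unsigned time elapsed. A \emph{crossing} of the time $s$ is a point of a line at time $s$.

Fix signs $f^m_x\in\{\pm1\}$, and view the diagram and the signs from a uniformly chosen site at time $0$. The \emph{pattern} of level $R$ is their restriction to the box $B_R\times[-R,R]$, without labels. It records the order of the events, but records their times only up to dyadic intervals of length $2^{-R}$. There are countably many patterns. The next three lemmas are proved in Section~\ref{sec:diagrams}.

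\begin{lemma}[Limit diagram]\label{lem:limit}
Along a subsequence, the patterns of all levels converge in law to those of a random diagram $\eta$ on $\Z^d\times\T$, with signs $f$. Its law $\PP$ is invariant under the translations of $\Z^d\times\T$, and has the following properties.
\begin{enumerate}
\item[(a)] The occupation numbers have finite moments of all orders, and the events have finite intensity. Almost surely all jumps are between neighbors, no two events are simultaneous, and none occurs at a dyadic time. Almost surely each worldline is defined at all times, and each line is either finite and closed, or has two halves of infinite duration.
\item[(b)] For $q\in[0,1]$, reversing each finite line independently with probability $q$ preserves $\PP$.
\end{enumerate}
\end{lemma}

Let $\eta^q$ be obtained from $\eta$ by reversing each \emph{infinite} line independently with probability $q$. Let $\PP^q$ be its law.

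A \emph{slab} is the product of a cube and a time interval with dyadic endpoints. It is \emph{quiet} if no event involves it. Almost surely, any two crossings of the same dyadic time lie in a common quiet slab.

Given two particles $u,v$ in a quiet slab, we \emph{switch} them by inserting the following events. First $u$ walks along a fixed shortest path to the site of $v$. Then a cross occurs if their colors agree, and a bar without change of colors occurs if they differ. Finally $u$ walks back. Nothing changes outside the slab. In both cases, the incoming part of each of the two lines is now joined to the outgoing part of the other.

\begin{lemma}[Switching]\label{lem:switch}
Let $q\in[0,1]$ and let $\mathcal N$ be a $\PP^q$-null event. Then $\PP^q$-almost surely there is no switch that puts the diagram in $\mathcal N$ for all choices of the times of the inserted events.
\end{lemma}

\begin{lemma}[Reversal of arcs]\label{lem:arcs}
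Let $E$ be an event that depends on finitely many signs, and on finitely many occupation numbers of color $0$ at dyadic times in $(0,1]$. Let $D$ be the number of $k$-tuples of disjoint arcs of $\eta$, with all endpoints in $B_S\times\{0\}$, whose simultaneous reversal makes $E$ occur. Then
\[
\E[D]\le C_k|B_S|^{2k}\,\PP(E)^{1/2},
\]
where $C_k$ does not depend on $E$ or $S$.
\end{lemma}

Several ingredients have a history. Crosses and bars come from the loop representations of quantum spin systems \cite{To93,AN94,Ue13}. A loop expansion for two copies of the classical XY model appears in \cite{EL23}. Swapping infinite parts of two copies at no cost in entropy is due to Sheffield \cite{Sh05}. The closest argument to ours is the chain swapping of Chandgotia, Sheffield and Wolfram \cite{CSW23}, who obtain a contradiction by reconnecting dimer paths with different slopes. Here the slope is replaced by the effect of a line on an arbitrary observable. We must also deal with lines of positive density, for which we use Lemma~\ref{lem:arcs}. The entropy argument behind Lemma~\ref{lem:switch} goes back to F\"ollmer \cite{Fo73}.

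We use the mass transport principle freely \cite{AL07}: for a transport rule that commutes with translations, the expected mass sent per unit volume equals the expected mass received.

\section{Uniqueness -- Proof of Theorem~\ref{theo:unique}}

The main step is the following statement about the limit diagram.

\begin{proposition}\label{prop:main}
Let $z_1,\dots,z_r$ be points of $\Z^d\times\T$ with dyadic times in $(0,1]$. Let $K$ be a bounded function of the occupation numbers at these points. Then $\E[f_0K(\mathbf n)]=\E[f_0K(\mathbf n')]$.
\end{proposition}

For $w=(x,s)$, let $K_w(\eta)$ be $f_x$ times the value of $K$ on the occupation numbers of color $0$ at $w+z_1,\dots,w+z_r$. Reversing all lines exchanges $\mathbf n$ and $\mathbf n'$. By Lemma~\ref{lem:limit}(b), it is therefore enough to prove
\begin{equation}\label{goal}
\E[K_0(\eta)]=\E[K_0(\eta^1)].
\end{equation}
Let $\F$ be the event that there are only finitely many infinite lines. We prove \eqref{goal} separately on $\F$ and on $\F^c$.

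\point \emph{The geometry of infinite lines.} The following two facts hold almost surely.

\smallskip
(A) \emph{If only finitely many infinite lines cross a dyadic time $s$, then the crossings of $s$ by each of them have positive density in $\Z^d$.}

To see this, number these lines in a uniformly random order. This preserves invariance under $\Z^d$. By the ergodic theorem, a stationary set that is not empty has positive density.

\smallskip
(B) \emph{If a line crosses some dyadic time $s$ infinitely often, then its crossings of any dyadic time $s'$ have neither a first nor a last element.}

Otherwise, let each crossing of $s$ send unit mass to that element. It would receive infinite mass, while the expected mass sent from a site is finite.

\smallskip
We claim that \emph{a line $P$ that crosses some dyadic time infinitely often crosses every dyadic time.}

Suppose that $P$ avoids the dyadic time $s_0$. If $\T$ is a circle, cut it open at $s_0$. By symmetry we may assume that $P$ lies below $s_0$. Let $s_+\le s_0$ be the supremum of its times. There are infinitely many worldlines, and at most two of them have an event at time $s_+$. So some worldline has no event in an open interval around $s_+$. This piece belongs to a line $P'$. Within the interval we can find dyadic times $s<s_+\le s'$ such that $P$ crosses $s$ but not $s'$. In particular $P'\ne P$.

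Switch $P$ and $P'$ in a thin quiet slab at time $s$. By (B), each half of $P$ crosses $s$ infinitely often. If $P'$ is finite, the switch splices it into $P$, and the new line crosses $s'$ a finite, positive number of times. If $P'$ is infinite, each of the two new lines contains one half of $P$, and one of them crosses $s'$. The crossings of $s'$ by that line have a first or a last element. In both cases the switched diagram violates (B). Lemma~\ref{lem:switch} with $q=0$ proves the claim.

Together with (A), the claim gives the following alternative.
\begin{itemize}
\item On $\F$, each infinite line crosses time $0$ with positive density.
\item On $\F^c$, each infinite line crosses a dyadic time that is crossed by infinitely many infinite lines.
\end{itemize}
For the second statement, suppose that a line $P$ is an exception. By (A) and the claim, $P$ crosses every dyadic time. So every dyadic time is crossed by only finitely many infinite lines. By (A) and the claim again, all infinite lines cross time $0$, and hence $\F$ holds.

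\point \emph{Infinitely many lines.} Fix $0<q<1$ and consider $\eta^q$. For a line or an arc $P$, let $\eta^{q,P}$ be the result of reversing $P$ in $\eta^q$, and put
\[
\Delta_P(w):=K_w(\eta^q)-K_w(\eta^{q,P}).
\]
Let $N_P(w)$ be the number of pairs $(j,u)$ such that $u$ is a point of $P$ located at $w+z_j$. If $N_P(w)=0$, then $\Delta_P(w)=0$. For a point $u$ of an infinite line $P$, located at $z$, define
\[
g(u):=\sum_{j=1}^r\frac{\Delta_P(z-z_j)}{N_P(z-z_j)} .
\]
Define $g_\ell(u)$ in the same way, with $P$ replaced by the arc that extends for a duration $\ell$ on each side of $u$. These functions are uniformly bounded, and $g_\ell(u)=g(u)$ for all large $\ell$.

Let $\sigma_P=1$ if $P$ was reversed in forming $\eta^q$, and $\sigma_P=-1$ otherwise. Given $\eta$, the expectation of $K_0(\eta^q)$ is a polynomial in $q$. Differentiating it, and then using translation invariance, we find
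\begin{equation}\label{russo}
\frac d{dq}\E\big[\one_{\F^c}K_0(\eta^q)\big]
=\E\Big[\one_{\F^c}\sum_P\sigma_P\Delta_P(0)\Big]
=\E\Big[\one_{\F^c}\sum_{u\text{ at }0}\sigma_{P(u)}\,g(u)\Big].
\end{equation}
The sums run over infinite lines and their points, and $P(u)$ is the line through $u$.

The expression $\E\sum_{u\text{ at }0}$ defines a finite measure on diagrams with a marked point. Moving all points of the infinite lines forward by a given duration is a bijection that preserves length and commutes with translations. By the mass transport principle, it preserves this measure. Birkhoff's theorem now shows that, almost surely, $g$ has an average $a(P)$ along each infinite line $P$, and that this average is \emph{the same in both directions}. The same holds for $g_\ell$, with an average $a_\ell(P)$. These averages are conditional expectations, so $a_\ell(P)\to a(P)$ by dominated convergence. Since $\sigma_P$ is constant along $P$, we may replace $g(u)$ by $a(P(u))$ in \eqref{russo}.

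Let $P$ and $P'$ be distinct infinite lines that cross a common dyadic time. Switching them produces a line made of the past half of $P$ and the future half of $P'$. A half line eventually leaves every bounded region, so the switch does not affect $g_\ell$ far along either half. The new line therefore has the average $a_\ell(P)$ in one direction and $a_\ell(P')$ in the other. By Lemma~\ref{lem:switch} these are equal. Letting $\ell\to\infty$, we conclude that almost surely
\begin{equation}\label{same}
a(P)=a(P')\qquad\text{whenever $P$ and $P'$ cross a common dyadic time.}
\end{equation}

Because $0<q<1$ and the reversals are independent, \eqref{same} also holds almost surely in $\eta^{q,P}$, for every infinite line $P$. Passing from $\eta^q$ to $\eta^{q,P}$ changes the sign of $g$ on $P$, and hence that of $a(P)$. At a point of another line $P'$, located at $z$, it changes $g$ only if $P$ passes through one of the points $z-z_i+z_j$. Let $\phi(P',P)$ be the lower frequency of such points along $P'$. Then $a(P')$ changes by at most $C\phi(P',P)$. Comparing \eqref{same} in the two diagrams gives
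\begin{equation}\label{phi}
2|a(P')|\le C\phi(P',P)
\end{equation}
for every infinite line $P\ne P'$ that crosses a common dyadic time with $P'$.

By Fatou's lemma, $\sum_P\phi(P',P)$ is at most the average along $P'$ of the total number of particles at the points $z-z_i+z_j$. This average is finite by Birkhoff's theorem and the moment bounds. On $\F^c$, \eqref{phi} holds for infinitely many $P$. Hence $a(P')=0$ for every infinite line $P'$, and \eqref{russo} vanishes. Integrating in $q$ proves \eqref{goal} on $\F^c$.

\point \emph{Finitely many lines.} Let $\bar K_R:=|B_R|^{-1}\sum_{x\in B_R}K_{(x,0)}$. By the ergodic theorem, $\bar K_R(\eta)$ and $\bar K_R(\eta^1)$ converge almost surely, to limits $\bar K(\eta)$ and $\bar K(\eta^1)$. Since $\F$ is translation invariant, it is enough to show that these limits agree on $\F$.

Suppose that they do not. Then there are $k\ge1$ and $\alpha,\theta>0$ such that, with probability $\alpha$, there are exactly $k$ infinite lines and $|\bar K(\eta)-\bar K(\eta^1)|>4\theta$. We show that the event
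\[
E:=\{|\bar K_R-\bar K_{R'}|>2\theta\}
\]
then has probability bounded below, when $R$ is large and $R'$ is much larger. This contradicts the convergence of $\bar K_R(\eta)$.

Work on the event that there are $k$ infinite lines. Below, a crossing means a crossing of time $0$ by one of them. Call a crossing at $x$ \emph{extreme} if fewer than $\epsilon|B_S|$ crossings of the same line in $x+B_S$ precede it, or fewer than $\epsilon|B_S|$ follow it. A cube with $(S+1)^d$ sites is contained in $x+B_S$ for each of its sites $x$. It therefore contains at most $2(\epsilon|B_S|+1)$ extreme crossings of each line. So for large $S$, the expected number of extreme crossings per site is at most $2^{d+2}k\epsilon$.

We make the following choices in order. In each of them we discard an event of probability at most $\alpha/8$.
\begin{enumerate}
\item Choose $R_0$ so that each line has a crossing in $B_{R_0}$.
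\item Choose $\epsilon$ so that $2^{d+2}k\epsilon|B_{R_0}|\le\alpha/8$. For large $S$, no crossing in $B_{R_0}$ is then extreme.
\item Take any $R$ so large that $|\bar K_R(\eta^1)-\bar K(\eta^1)|<\theta$.
\item Let the \emph{core} of a line be the smallest arc that contains its crossings in $B_{R_0}$ and all its points that enter into $\bar K_R$. Choose $S$ so large that each core contains fewer than $\epsilon|B_S|/2$ crossings, and $|B_{S+R_0}|\le2|B_S|$.
\end{enumerate}
With probability at least $\alpha/2$, each line now has at least $\epsilon|B_S|/2$ crossings in $B_{S+R_0}$ before its core, and at least as many after it. Select one of each kind on each line, and reverse the $k$ arcs between them. There are at least $(\epsilon|B_S|/2)^{2k}$ ways to do this, and only finitely many.

In each of the resulting diagrams, $\bar K_R$ takes the value $\bar K_R(\eta^1)$. On the other hand, only finitely many of the $K_{(x,0)}$ have changed. So if $R'$ is large enough, then outside a further event of probability $\alpha/4$, all these diagrams have $|\bar K_{R'}-\bar K(\eta)|<\theta$. They then belong to $E$, and Lemma~\ref{lem:arcs} gives
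\[
\frac\alpha4\Big(\frac{\epsilon|B_S|}2\Big)^{2k}\le C_k(2|B_S|)^{2k}\,\PP(E)^{1/2}.
\]
The factors $|B_S|^{2k}$ cancel, and $\epsilon$ does not depend on $R$ or $R'$. This is the lower bound we wanted. The proof of Proposition~\ref{prop:main} is complete.

\point \emph{From occupation numbers to observables.} We show that
\begin{equation}\label{two}
\frac1{|\Lambda_m|}\sum_x\big|\langle O_x\rangle_m-\langle O_x\rangle'_m\big|\to0 .
\end{equation}
By Lemma~\ref{lem:bounds}(a), we may truncate the occupation numbers and assume that $O=|\nu'\rangle\langle\nu|$, where $\nu,\nu'$ are configurations of a cube $A$. We may assume that they have the same number of particles, since otherwise both expectations vanish. If $\beta=\infty$, we take $\beta_m$ so large that all the expectations in \eqref{two} are within $1/m$ of their ground state values.

Let $\tau<1/2$ be dyadic. Let $G$ be the event that the occupation process on $A$ equals $\nu$ at time $1/2$ and $\nu'$ at time $1/2+\tau$, and that no particle enters or leaves $A$ in between. Let $H_A$ and $H_{A^c}$ be the parts of $H=H_m$ inside and outside $A$. Then
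\[
\PP_m(G)=\langle\nu'|e^{-\tau H_A}|\nu\rangle\,Y,\qquad Y:=Z^{-1}\Tr\big(e^{-(\beta_m-\tau)H}\,O\otimes e^{-\tau H_{A^c}}\big).
\]
Also $\langle O\rangle_m=Z^{-1}\Tr(e^{-(\beta_m-\tau)H}Oe^{-\tau H})$. Expand the last exponential. The paths with no jump touching $A$ contribute $e^{-\tau e_\nu}Y$, where $e_\nu$ is the diagonal energy of $\nu$. The other paths contribute at most the weighted number of such jumps, which is at most $C\tau$ by Lemma~\ref{lem:bounds}(a) and (b). Hence
\begin{equation}\label{estimator}
\Big|\langle O\rangle_m-\frac{\PP_m(G)}{\langle\nu'|e^{-\tau H_A}|\nu\rangle}\Big|\le C\tau
\end{equation}
whenever the denominator is positive. The constant does not depend on $m$, on $\tau$ or on the position of $A$.

For all but $o(|\Lambda_m|)$ translates of $A$, and for both sequences, the denominator is within $o(1)$ of its value for \eqref{BH}, which is positive. Let $f^m_x$ be the sign of $\langle O_x\rangle_m-\langle O_x\rangle'_m$. In the limit diagram, $G$ is determined by the occupation numbers at dyadic times in $(0,1]$, because no two events are simultaneous. By the monotone class theorem, Proposition~\ref{prop:main} therefore holds for $K=\one_G$. With \eqref{estimator}, this shows that every limit point of the left side of \eqref{two} is at most $C\tau$. Since $\tau$ is arbitrary, \eqref{two} follows.

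\point \emph{The limit state.} Let $\omega_L$ be the Gibbs state on the torus. Suppose that $\omega_{L_m}(O)\to b$ and $\omega_{L'_m}(O)\to b'$. Tile the cube of side $L_mL'_m$ by decoupled tori, either of side $L_m$ or of side $L'_m$. Both tilings give admissible sequences, whose Gibbs states are products. So \eqref{two} gives $b=b'$. Thus $\omega:=\lim\omega_L$ exists, and it is translation invariant. Taking the torus as the second sequence in \eqref{two} proves \eqref{unique}. \qed

\section{Continuity -- Proof of Theorem~\ref{theo:cont}}

Let $(t_m,U_m,\mu_m)\to(t,U,\mu)$ at fixed $\beta$, and let $\omega^{(m)}$ be the corresponding limit states. Choose $L_m\to\infty$ so that the expectation of $O$ on the torus of side $L_m$, with the $m$-th parameters, is within $1/m$ of $\omega^{(m)}(O)$. These tori form an admissible sequence for $(t,U,\mu)$, and their states are translation invariant. Theorem~\ref{theo:unique} gives $\omega^{(m)}(O)\to\omega(O)$. For $\beta<\infty$ the state depends only on $(\beta t,\beta U,\beta\mu)$, so continuity in $\beta$ follows as well.

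By Lemma~\ref{lem:bounds}(c) and tiling,
\begin{equation}\label{tile}
|p_{kL}-p_L|\le C/L\qquad\text{for all }k\ge1 .
\end{equation}
Hence $p=\lim p_L$ exists. The increments of $p_L$ in $t$, $U$ and $\mu$ are integrals of expectations of local observables. These expectations are locally bounded and converge. By dominated convergence, the partial derivatives of $p$ are the corresponding expectations in $\omega$, which are continuous. The derivative in $\beta$ is again obtained by scaling. \qed

\section{The condensate fraction -- Proof of Theorem~\ref{theo:cond}}

\point Since $\langle\cdot\rangle_{\epsilon,L}$ is translation invariant, passing to Fourier space gives, for $L>2R$,
\[
\frac{\langle N_0\rangle_{\epsilon,L}}{L^d}\le\frac1{|B_R|^2}\sum_{x,y\in B_R}\langle a_x^*a_y\rangle_{\epsilon,L}.
\]
The perturbation $-\epsilon N_0$ adds $\epsilon L^{-d}$ to the chemical potential and to each $t_{xy}$, $x\ne y$. So it gives an admissible sequence whenever $\epsilon\to0$ and $L\to\infty$, at any relative speed. By Theorem~\ref{theo:unique}, the right side then converges to the average in \eqref{rho0}. Letting $R\to\infty$ shows that both limits in \eqref{FH} are at most $\rho_0$.

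\point Let $p_L(\epsilon)$ be the pressure of $H_L-\epsilon N_0$, with $\epsilon\le1$. Divide the torus of side $kL$ into cubes of side $L$, and subtract from $H_{kL}$ the operator $\epsilon N_0$ of each cube. By Lemma~\ref{lem:bounds}(c), the resulting pressure is at most $p_L(\epsilon)+C/L$. By convexity in $\epsilon$, it is at least
\[
p_{kL}+\epsilon L^{-2d}\sum_{x,y\in\{1,\dots,L\}^d}\omega_{kL}(a_x^*a_y).
\]
Let $k\to\infty$. Using \eqref{tile} and the remark after \eqref{rho0}, we obtain $p_L(\epsilon)-p_L\ge\epsilon\rho_0-C/L$. By convexity once more,
\begin{equation}\label{convex}
\frac{\langle N_0\rangle_{\epsilon,L}}{L^d}\ge\frac{p_L(\epsilon)-p_L}\epsilon\ge\rho_0-\frac C{\epsilon L}.
\end{equation}
This proves \eqref{FH}.

\point Let $p_L^h$ be the pressure in the field $h$. It is even and convex in $h$. So for $0<h'<h$,
\[
2(h-h')\langle a_x\rangle^{h'}_L\le p_L^h-p_L .
\]
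Completing the square gives $h\sum_x(a_x+a_x^*)\le\epsilon N_0+h^2L^d/\epsilon$, and hence $p^h_L\le p_L(\epsilon)+h^2/\epsilon$. Let $L\to\infty$ and then $h'\to0$. By the first inequality in \eqref{convex} and by \eqref{FH},
\[
2hm_*\le\epsilon(\rho_0+o(1))+h^2/\epsilon\qquad\text{as }\epsilon\to0 .
\]
If $m_*>0$, the choice $h=\epsilon m_*$ gives $m_*^2\le\rho_0$. \qed

\section{The Mott transition -- Proof of Theorem~\ref{theo:mott}}

The argument combines the local characterization of ground states \cite{BKR78} with a double commutator bound like that of \cite{TW21}. Theorem~\ref{theo:cont} is what allows us to reach the endpoints of the plateau.

Write $H(\mu)$ for the Hamiltonian, and fix $\mu,\mu'\in[\mu_-,\mu_+]$. By Theorem~\ref{theo:cont}, the density is constant on this \emph{closed} interval and equals $\partial p/\partial\mu$. So in the ground state of $H_L(\mu)$, the expectation of $H_L(\mu')$ exceeds its minimum by only $o(L^d)$.

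Let $A$ be an operator of finite rank on the Fock space of a cube $B$. Apply the channel with Kraus operators $\sqrt sA$ and $\sqrt{1-sA^*A}$ on each of $cL^d$ translates of $B$, chosen at mutual distance at least $2$. Each term of the Hamiltonian meets at most one translate. The expectation of $H_L(\mu')$ therefore changes by
\[
cL^d\big(s\operatorname{Re}\omega_L(A^*[H(\mu'),A])+O(s^2)\big).
\]
This is at least $-o(L^d)$. Letting $L\to\infty$ and then $s\to0$, we find that the state $\omega$ at $\mu$ satisfies $\operatorname{Re}\omega(A^*[H(\mu'),A])\ge0$.

By truncation and Lemma~\ref{lem:bounds}(a), this holds for $A=b:=\sum_{x\in B}a_x$ with $\mu'=\mu_-$, and for $A=b^*$ with $\mu'=\mu_+$. Adding the two inequalities gives
\[
\operatorname{Re}\omega\big([b^*,[H(0),b]]\big)+\mu_-\,\omega(b^*b)-\mu_+\,\omega(bb^*)\ge0 .
\]
The double commutator is a sum of $O(|B|)$ local terms, and $bb^*=b^*b+|B|$. Hence $(\mu_+-\mu_-)\,\omega(b^*b)\le C|B|$, so that $\rho_0=0$.

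Finally, $\rho_0$ is the infimum over $R$ of the averages in \eqref{rho0}, and these are continuous in the parameters. So $\rho_0$ is upper semicontinuous. Being nonnegative, it is continuous wherever it vanishes. \qed

\section{Bounds on the occupation numbers -- Proof of Lemma~\ref{lem:bounds}}\label{sec:bounds}

In an eigenbasis of $H$, the inequality $s\ge1-e^{-s}$ gives
\[
\beta\langle A^*[H,A]\rangle\ge\langle A^*A\rangle-\langle AA^*\rangle .
\]
Take $A=a_x^k$, for which
\[
[H,a_x^k]=ka_x^{k-1}\sum_yt_{xy}a_y+k\mu_xa_x^k-U\Big(kn_x+\frac{k(k-1)}2\Big)a_x^k .
\]
Let $M_k:=\max_y\langle n_y^k\rangle$, which is finite in finite volume because $U>0$. By H\"older's inequality, $|\langle a_x^{*k}a_x^{k-1}a_y\rangle|\le M_k$. It follows that $\langle a_x^{*(k+1)}a_x^{k+1}\rangle\le C_k(1+M_k)$, and hence $M_{k+1}\le C_k(1+M_k)$ for $k\ge1$. Since $M_1\le M_2^{1/2}$, the case $k=1$ bounds $M_2$. Induction then gives (a).

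For (b), let $p_i$ be the Gibbs weights and $\theta=s/\beta$. Expand the trace in an eigenbasis, and use $p_i^{1-\theta}p_j^\theta\le p_i+p_j$ and $2|A_{ij}B_{ji}|\le|A_{ij}|^2+|B_{ji}|^2$.

For (c), interpolate linearly between the two Hamiltonians, differentiate $\log Z$, and apply (a). \qed

\section{Diagrams -- Proof of Lemmas~\ref{lem:limit}, \ref{lem:switch} and~\ref{lem:arcs}}\label{sec:diagrams}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Consider a time interval of length $\tau$. The expected number of events at a site in this interval is $\tau$ times the expectation of the corresponding terms of $\HH$. The expected number of pairs of distinct events at two given sites is a double integral of a correlation of two such terms. By Lemma~\ref{lem:bounds}(a) and (b), these numbers are at most $C\tau$ and $C\tau^2$. The expected number of jumps between $x$ and sites that are not its neighbors is at most $C\tau$ times the sum of $\delta^m_x$ over the two sequences. This tends to zero on average.

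The patterns are therefore tight, and a diagonal argument gives a consistent family of limit laws. This family defines a translation invariant diagram with only nearest neighbor jumps. The bounds $C\tau$ and $C\tau^2$ pass to the limit. They exclude events at dyadic times, and simultaneous events.

Suppose that a worldline, or a half of a line, had infinitely many events within a finite duration. Take the last unit of duration before they accumulate, or the whole curve if it is shorter. Let each event on this piece spread unit mass uniformly over the piece. The mass received would be infinite, although the events have finite intensity. This proves (a).

We record an observation that will be used again. Fix a box, and a finite set of patterns in it that have only nearest neighbor jumps. By \eqref{weight}, for diagrams with these patterns, changing colors inside the box multiplies the weight by
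\begin{equation}\label{ratio}
1+o(1).
\end{equation}
This holds uniformly over all but $o(|\Lambda_m|)$ positions of the box.

Reversing independently the lines that are contained in the box is a symmetric Markov kernel on diagrams. By \eqref{ratio}, it preserves $\PP$. Letting the box grow proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
\point \emph{A reference measure.} Let $H^*$ have the coefficients $U$, $\mu$ and
\[
t^*_{xy}:=\max\big(t^{(0)}_{xy},\,t^{(1)}_{xy},\,t\one_{|x-y|=1}\big).
\]
For $0<\lambda\le1$, let $\Q$ be the normalized measure \eqref{weight} with $H^*$ for both colors, and with a fourth kind of event. This event, a \emph{cut}, has weight $\lambda$, and at a cut one particle may take either color. Let $\mathsf F_i$ change the color of particle $i$, and let $N$ be the number operator. The cuts add $-\lambda\sum_i(1+\mathsf F_i)$ to $\HH$. So the normalization of $\Q$ satisfies
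\[
Z^*\le\big(\Tr e^{-\beta_m(H^*-2\lambda N)}\big)^2 .
\]

Let $\PP_m^\lambda$ be obtained from $\PP_m$ by adding Poisson cuts at rate $\lambda$ along the worldlines, without changing any color. Its density with respect to $\Q$ is
\[
\frac{Z^*}{ZZ'}\ e^{-\lambda\beta_mM}\prod_{\mathrm{jumps}}\frac{t^{(c)}_{xy}}{t^*_{xy}}\ \exp\int(W^*-W)\,ds .
\]
The two middle factors are at most $1$. By Lemma~\ref{lem:bounds}(a) and (c), the relative entropy therefore satisfies
\begin{equation}\label{entropy}
S(\PP^\lambda_m\,|\,\Q)\le C(\lambda+o(1))\,\beta_m|\Lambda_m|\qquad\text{as }m\to\infty .
\end{equation}

The cuts divide the lines into arcs. We count a line without cuts as a single arc. Reverse each arc independently with probability $q$, and call the resulting law $\PP_m^{\lambda,q}$. This operation preserves $\Q$, since the weights of $\Q$ do not depend on the colors. Relative entropy does not increase under a Markov kernel, so $\PP_m^{\lambda,q}$ also satisfies \eqref{entropy}.

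Let $m\to\infty$ and then $\lambda\to0$. We claim that the patterns of $\PP_m^{\lambda,q}$ converge to those of $\PP^q$. For fixed $\lambda$, each half of an infinite line of $\eta$ meets a cut. So the arcs through a given box are determined in a larger box, with high probability, and distinct lines are reversed independently. As $\lambda\to0$, two given points of the same line belong to the same arc with probability tending to $1$. In the limit, all lines are thus reversed independently with probability $q$. By Lemma~\ref{lem:limit}(b), the resulting law is $\PP^q$.

\point \emph{Resampling a slab.} Fix a slab. Its \emph{exterior} $\xi$ is the diagram with the inside of the slab erased. The exterior still records the jumps into and out of the slab, and which loose ends belong to the same particle. Call $\xi$ \emph{good} if it can be filled in by a quiet slab containing at most $n$ particles.

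If $\xi$ is good, then under $\Q$ the switch of any two given particles has conditional probability at least $c>0$. The constant $c$ depends on $n$ and on the shape of the slab, but not on $m$, $\lambda$ or the position of the slab. Indeed, the total weight of all fillings is bounded above. The weight of the switch is bounded below, because $t^*_{xy}\ge t$ between neighbors and $U>0$.

Take $R$ so large that the box of level $R$ contains the slab. Tile space-time, up to a negligible part, by disjoint translates of this box. Under $\Q$, given the labeled diagram outside all the translated slabs, their fillings are independent. Relative entropy with respect to a product measure is superadditive. So the expected conditional relative entropies of the individual fillings add up to at most the right side of \eqref{entropy}. By Pinsker's inequality, the conditional laws of a filling under $\PP^{\lambda,q}_m$ and under $\Q$ differ in total variation by at most $C_R(\lambda+o(1))^{1/2}$, on average over the slabs.

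Average over the position of the tiling, and take the two limits. We obtain
\begin{equation}\label{finite}
\E^q\sum_{u,v}\Phi(\xi,u,v)\,\one\{\text{the slab contains the switch of }u,v\}\ \ge\ c\ \E^q\sum_{u,v}\Phi(\xi,u,v)
\end{equation}
for every bounded $\Phi\ge0$ that vanishes unless $\xi$ is good, and depends on $\xi$ through its pattern of level $R$. By the monotone class theorem, the last restriction can be removed.

Let $\Phi$ be the indicator that $\xi$ is good and that switching $u$ and $v$ leads into $\mathcal N$ for all choices of the times. The left side of \eqref{finite} vanishes, and so the right side does too. There are only countably many slabs and values of $n$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:arcs}]
By monotone convergence, we may count only arcs that lie in a fixed box, and only diagrams whose pattern in that box belongs to a fixed finite set. The count is then a bounded function of a pattern, so we can estimate it under $\PP_m$.

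Reversing $k$ disjoint arcs produces a diagram with $2k$ ordered \emph{defects}, which are changes of color at time $0$ in $B_S$. Each such diagram arises in at most $2^k$ ways, since an arc is determined by its endpoints and the direction in which it leaves the first of them. By \eqref{ratio}, its weight is at least half the original weight, for large $m$ and for all but $o(|\Lambda_m|)$ positions of the box.

The total weight of the diagrams that have $2k$ such defects and belong to $E$ is at most
\[
\Tr\big(e^{-\beta_m\HH/2}\,T_E\,X^{2k}\big),\qquad X:=\sum_i\one_{x_i\in B_S}\mathsf F_i .
\]
Here $T_E$ is the part of the Feynman--Kac expansion of $e^{-\beta_m\HH/2}$ in which $E$ occurs. It is well defined because $\beta_m/2\ge1$. In the basis of occupation numbers, $0\le T_E\le e^{-\beta_m\HH/2}$ entry by entry. Therefore
\[
\Tr T_E^*T_E\le\Tr\big(e^{-\beta_m\HH/2}T_E\big)=ZZ'\,\PP_m(E).
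\]
By the Cauchy--Schwarz inequality for traces, the total weight above is at most
\[
ZZ'\,\langle X^{4k}\rangle^{1/2}\,\PP_m(E)^{1/2}.
\]
The operator $X$ commutes with the number of particles in $B_S$, and $|X|$ is bounded by that number. So $\langle X^{4k}\rangle\le C_k|B_S|^{4k}$ by Lemma~\ref{lem:bounds}(a). It remains to divide by $ZZ'$, average over the position of the box using the concavity of the square root, and let $m\to\infty$.
\end{proof}

\begin{thebibliography}{FWGF89}

\bibitem[AL07]{AL07} D.~Aldous, R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem[AN94]{AN94} M.~Aizenman, B.~Nachtergaele, \emph{Geometric aspects of quantum spin states}, Comm. Math. Phys. \textbf{164} (1994), 17--63.

\bibitem[BKR78]{BKR78} O.~Bratteli, A.~Kishimoto, D.~W.~Robinson, \emph{Ground states of quantum spin systems}, Comm. Math. Phys. \textbf{64} (1978), 41--48.

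\bibitem[BLU16]{BLU16} C.~Benassi, B.~Lees, D.~Ueltschi, \emph{Correlation inequalities for the quantum XY model}, J. Stat. Phys. \textbf{164} (2016), 1157--1166.

\bibitem[Bo06]{Bo06} T.~Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields \textbf{135} (2006), 153--168.

\bibitem[CJL21]{CJL21} E.~A.~Carlen, I.~Jauslin, E.~H.~Lieb, \emph{Analysis of a simple equation for the ground state of the Bose gas II: monotonicity, convexity and condensate fraction}, SIAM J. Math. Anal. \textbf{53} (2021), 5322--5360.

\bibitem[CSW23]{CSW23} N.~Chandgotia, S.~Sheffield, C.~Wolfram, \emph{Large deviations for the 3D dimer model}, arXiv:2304.08468.

\bibitem[EL23]{EL23} D.~van Engelenburg, M.~Lis, \emph{An elementary proof of phase transition in the planar XY model}, Comm. Math. Phys. \textbf{399} (2023), 85--104.

\bibitem[FFU06]{FFU06} R.~Fern\'andez, J.~Fr\"ohlich, D.~Ueltschi, \emph{Mott transition in lattice boson models}, Comm. Math. Phys. \textbf{266} (2006), 777--795.

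\bibitem[Fo73]{Fo73} H.~F\"ollmer, \emph{On entropy and information gain in random fields}, Z. Wahrsch. Verw. Gebiete \textbf{26} (1973), 207--217.

\bibitem[FPP26]{FPP26} S.~Farhat, D.~P\'erice, S.~Petrat, \emph{Ground state energy of the Bose--Hubbard model with large coordination number with a polaron-type quantum de Finetti theorem}, arXiv:2603.29562.

\bibitem[FWGF89]{FWGF89} M.~P.~A.~Fisher, P.~B.~Weichman, G.~Grinstein, D.~S.~Fisher, \emph{Boson localization and the superfluid-insulator transition}, Phys. Rev. B \textbf{40} (1989), 546--570.

\bibitem[KLS88]{KLS88} T.~Kennedy, E.~H.~Lieb, B.~S.~Shastry, \emph{The XY model has long-range order for all spins and all dimensions greater than one}, Phys. Rev. Lett. \textbf{61} (1988), 2582--2584.

\bibitem[KT93]{KT93} T.~Koma, H.~Tasaki, \emph{Symmetry breaking in Heisenberg antiferromagnets}, Comm. Math. Phys. \textbf{158} (1993), 191--214.

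\bibitem[Li63]{Li63} E.~H.~Lieb, \emph{Simplified approach to the ground-state energy of an imperfect Bose gas}, Phys. Rev. \textbf{130} (1963), 2518--2528.

\bibitem[LSY05]{LSY05} E.~H.~Lieb, R.~Seiringer, J.~Yngvason, \emph{Justification of $c$-number substitutions in bosonic Hamiltonians}, Phys. Rev. Lett. \textbf{94} (2005), 080401.

\bibitem[MMP78]{MMP78} A.~Messager, S.~Miracle-Sol\'e, C.~Pfister, \emph{Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model}, Comm. Math. Phys. \textbf{58} (1978), 19--29.

\bibitem[MNW26]{MNW26} N.~Mokrza\'nski, M.~Napi\'orkowski, J.~Wojtkiewicz, \emph{Ground state energy of the dilute Bose--Hubbard gas on Bravais lattices}, arXiv:2602.16566.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Ground-state condensation in the dilute hard-sphere gas}, preprint (2026), github.com/openai/math.

\bibitem[Ra20]{Ra20} A.~Raoufi, \emph{Translation-invariant Gibbs states of the Ising model: general setting}, Ann. Probab. \textbf{48} (2020), 760--777.

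\bibitem[RT26]{RT26} C.~Rayudu, J.~Takahashi, \emph{Spectral gap of Lee--Yang Hamiltonians}, arXiv:2607.10765.

\bibitem[SF71]{SF71} M.~Suzuki, M.~E.~Fisher, \emph{Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models}, J. Math. Phys. \textbf{12} (1971), 235--246.

\bibitem[Sh05]{Sh05} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem[To93]{To93} B.~T\'oth, \emph{Improved lower bound on the thermodynamic pressure of the spin $1/2$ Heisenberg ferromagnet}, Lett. Math. Phys. \textbf{28} (1993), 75--84.

\bibitem[TW21]{TW21} H.~Tasaki, H.~Watanabe, \emph{Off-diagonal long-range order implies vanishing charge gap}, arXiv:2105.10692.

\bibitem[Ue13]{Ue13} D.~Ueltschi, \emph{Random loop representations for quantum spin systems}, J. Math. Phys. \textbf{54} (2013), 083301.

\end{thebibliography}

\end{document}
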